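# A proof of the Erdős–Purdy conjecture on congruent simplices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$, we prove that $n$ points in $\mathbb R^d$ span $O(n^{d/2})$ congruent copies of any given simplex if $d$ is even, and $O(n^{d/2-1/6})$ if $d$ is odd. The Lenz construction attains both bounds. This proves the conjectures of Erdős–Purdy and Agarwal–Sharir, with no $\varepsilon$ in the exponent.

## 1. Introduction

Let $C(d,k,n)$ be the maximum number of mutually congruent $k$-vertex simplices spanned by $n$ points in $\mathbb R^d$. Put
$$
\beta=\beta(d)=\begin{cases}d/2,& d\text{ even},\\ d/2-1/6,& d\text{ odd}.\end{cases}
$$
Erdős and Purdy [EP] and Agarwal and Sharir [AS] conjectured that $C(d,k,n)=O(n^{\beta})$ for $d\ge4$ and $k\le d$. See [FK, Conjecture 1] for this formulation.

For $k\le d/2$ the order of magnitude is $n^k$. In that range, Clemen, Dumitrescu and Liu [CDL] and Clemen and Liu [CL] found precise asymptotics for the maximum number $S_d^k(n)$ of regular simplices of arbitrary sizes. The conjecture concerns the range $k>d/2$, where the best previous results were as follows.

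- Agarwal and Sharir [AS] proved $C(d,k,n)=O(n^{d/2+\varepsilon})$ for $4\le d\le7$ and $k\le d-1$. They also proved $C(5,3,n)=\Theta(n^{7/3})$.
- Frankl and Kupavskii [FK] proved $C(d,k,n)=O(n^{5d/8+k/8+\varepsilon})$ in general, which is $O(n^{3d/4+\varepsilon})$ for $k\le d$. They also proved the conjecture for $(d,k)=(7,4)$, and up to a factor $n^\varepsilon$ for $k=\lfloor d/2\rfloor+1$.

We prove the conjecture in full.

**Theorem 1.** *For all $d\ge4$ and $k\le d+1$, we have $C(d,k,n)=O_d(n^{\beta(d)})$.*

**Corollary 2.** *Let $d\ge4$.*

1. *For every $k\le d$, $C(d,k,n)=\Theta(n^{\min(k,\beta)})$. For $k\le2\lfloor d/2\rfloor$, the maximum number of unit regular $k$-vertex simplices has the same order.*
2. *Every finite pattern has $O_d(n^\beta)$ congruent copies and $O_d(n^{\beta+1})$ similar copies among $n$ points in $\mathbb R^d$. In particular, $S^k_d(n)=O(n^{\beta+1})$.*

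For similar simplices, the general bound in [FK] was $O(n^{5d/8+k/8+2+\varepsilon})$.

*Proof of Corollary 2.* Take $\lfloor d/2\rfloor$ mutually orthogonal unit circles centred at the origin, and replace one by a 2-sphere if $d$ is odd. Put $\Omega(n)$ inscribed squares on each circle. On the sphere, put $\Omega(n)$ points with $\Omega(n^{4/3})$ orthogonal pairs [EHP].

For $k\le d/2$, points from different components give $\Omega(n^k)$ regular simplices of side $\sqrt2$. For $d/2<k\le2\lfloor d/2\rfloor$, choose a point or an orthogonal pair from each circle, and an orthogonal pair from the sphere. This gives $\Omega(n^\beta)$ such simplices. Adding the origin as a vertex covers odd $k=d$.

A copy of a pattern is determined by the image of a maximal affinely independent subset, so it suffices to prove part 2 for simplices. For similar copies, fix the first vertex. Let $n_t$ be the number of points whose distance from it is $t$ times an edge length of the simplex. Then $\sum_t n_t=O(n)$, so this vertex lies in $O(\sum_t n_t^\beta)=O(n^\beta)$ copies. ∎

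**Outline.** For $k\le d-2$ we use divide and conquer, keeping track of spheres and their orthogonality relations as in [AS, FK]. We shrink all vertex classes at the same rate. This leads to a linear program that can be bounded in every dimension (Section 3).

For $k\in\{d-1,d\}$ that recursion is too weak. Instead, we show that a minimal counterexample has a nondegeneracy property, and that this property implies an inequality for the information shared by two vertices (Sections 4 and 6). The inequality is a two-sided relative of the Elekes–Tóth incidence bound [ET]. For $k=d$ it gives the exponent $(d+2)/3$, which [FK] obtained for unit simplices when the unit distance graph is $K_{t,t}$-free. Since $(d+2)/3=\beta$ for $d=4,5$, these dimensions need a further saving. We obtain it by adapting Zahl's approach to unit distances in $\mathbb R^3$ [Z] (Section 5).

## 2. Spheres and cuttings

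Implicit constants depend only on $d$ unless indicated otherwise. A *simplex* is a tuple of $k$ affinely independent points, with edge lengths $\rho_{ij}$. A *copy* is a tuple $(x_1,\dots,x_k)$ with $|x_i-x_j|=\rho_{ij}$. We write $x_T=(x_l)_{l\in T}$ and $x_{-l}=x_{[k]\setminus\{l\}}$. We will use the following observation.

**(G)** If $o\in\operatorname{aff}(x_{[k]})$ has nonzero $l$-th barycentric coordinate, then $o$ and $x_{-l}$ determine $x_l$ up to two choices.

Indeed, $x_l$ lies in $\operatorname{aff}(o,x_{-l})$, and $x_{-l}$ spans a hyperplane of that flat.

Let $S(p,\rho)$ be the hypersphere with centre $p$ and radius $\rho>0$. A *sphere* is a nonempty intersection of hyperspheres, where the empty family gives $\mathbb R^d$. Thus a sphere is $\mathbb R^d$, a round sphere of positive dimension, or a set of one or two points (of dimension $0$). A proper subsphere of a positive-dimensional sphere has smaller dimension, so a strict chain of spheres has at most $d+2$ members. The *hull* $\langle Q\rangle$ is the intersection of all spheres containing $Q$.

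For a round sphere $\Sigma$, let $L(\Sigma)$ be the direction space of its affine span. Its *axis* is the set of points equidistant from all points of $\Sigma$. This is the translate of $L(\Sigma)^\perp$ through the centre. If all distances between two round spheres are equal, then each lies in the axis of the other, and their direction spaces are orthogonal.

We use four published results.

- **Guth [G].** For a finite set $\Gamma$ of hyperspheres and $D\ge1$, there is a nonzero polynomial $f$ of degree at most $D$ such that each component of $\mathbb R^d\setminus Z(f)$ meets $O(|\Gamma|/D)$ members of $\Gamma$.
- **Barone–Basu [BB].** If $\deg f\le D$, a $v$-dimensional sphere meets $O(D^v)$ components of $\mathbb R^d\setminus Z(f)$.
- **Clarkson et al. [CEGSW].** Any given distance occurs $O(n^{4/3})$ times among $n$ points on a 2-sphere.
- **Zahl [Z, Section 3].** There is an absolute constant $D_0$ with the following property. Suppose that no algebraic surface of degree at most $D_0$ contains more than $m^{2/3}$ of $m$ given circles in $\mathbb R^3$. Then the circles can be cut into $O_\varepsilon(m^{4/3+\varepsilon})$ arcs such that any two points lie on at most one common arc.

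A hypersphere *splits* a set if it contains some but not all of its points.

**Lemma 3.** *Let $Q\subset\mathbb R^d$ be finite, let $\Gamma_1,\dots,\Gamma_d$ be finite multisets of hyperspheres, and let $D\ge1$. There is a partition of $Q$ such that:*

*(a) for each $j$, each part is split by $O(|\Gamma_j|/D)$ members of $\Gamma_j$;*

*(b) every $v$-dimensional sphere meets $O(D^v)$ parts, and every circle can be divided into $O(D)$ arcs, each meeting at most one part.*

*Proof.* Surround each hypersphere $S$ by a concentric shell so thin that its closure misses $Q\setminus S$. Choose the widths so that all boundary hyperspheres are distinct. Apply Guth's theorem to the boundaries coming from each $\Gamma_j$, and let $f$ be the product of the resulting polynomials.

Choose a vector $z$ such that $Q+z$ avoids $Z(f)$, and so short that translation by $z$ moves no point of $Q$ into or out of a shell. Partition $Q$ according to the component of $\mathbb R^d\setminus Z(f)$ containing $q+z$.

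If $S$ splits a part, the corresponding component meets a boundary of the shell of $S$. This gives (a). For (b), apply Barone–Basu to the translated sphere and Bézout's theorem to the translated circle. A circle whose translate lies in $Z(f)$ misses $Q$. ∎

## 3. Simplices with at most $d-2$ vertices

Put $\alpha=d/2-1/6$. We prove a slightly stronger statement than Theorem 1 in this range.

**Proposition 4.** *Let $d\ge4$. If $d\ge6$, assume Theorem 1 in dimension $d-2$. Let $k\le d-2$ and $s\ge1$. Suppose each of $P_1,\dots,P_k\subset\mathbb R^d$ has at most $n$ points, and at most $s$ on any circle. Then the number of copies of a given simplex in $P_1\times\dots\times P_k$ is $O(W(n))$, where*
$$W(n)=n^\alpha\min(n,s)^{\beta-\alpha}.$$

Consider spheres $\Sigma_1,\dots,\Sigma_k$ of dimensions $\lambda_i\ge2$. For $i\ne j$, write $i\sim j$ unless $|p-q|=\rho_{ij}$ for all $p\in\Sigma_i$ and $q\in\Sigma_j$. Let $N(i)$ be the neighbourhood of $i$ in this graph. Call $i$ *full* if $\Sigma_i=\mathbb R^d$. A full index is adjacent to all others.

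If $J$ is a nonempty independent set of non-full indices, the spaces $L(\Sigma_i)$, $i\in J$, are mutually orthogonal. The axes of these spheres therefore have a common point. Fix one and call it $o_J$.

**Lemma 5.** *Let $k\le d-2$. Suppose some copy in $\Sigma_1\times\dots\times\Sigma_k$ has no $o_J$ in its affine span. Then there are $\tau_i\ge0$ with*
$$\lambda_j\tau_j+\sum_{i\sim j}\tau_i\ge1\quad(j\in[k]),\qquad \sum_i\lambda_i\tau_i<\alpha. \tag{1}$$

*Proof.* Put $m_i=\dim\operatorname{aff}\Sigma_i$. We claim that for disjoint $B,J\subset[k]$ with $J$ independent,
$$|B|+\sum_{i\in J}\bigl(m_i-|N(i)\cap B|\bigr)\le d. \tag{2}$$
This is immediate if $J$ is empty or is a single full index. Otherwise take the given copy. The vectors $x_j-o_J$, $j\in B$, span a space $V$ of dimension $|B|$. If $i\in J$ and $j\not\sim i$, both $x_j$ and $o_J$ lie on the axis of $\Sigma_i$. Hence
$$\dim\bigl(L(\Sigma_i)\cap V^\perp\bigr)\ge m_i-|N(i)\cap B|.$$
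These subspaces and $V$ are mutually orthogonal, which proves (2).

By linear programming duality, it suffices to show that $P:=\sum_ip_i<\alpha$ whenever
$$p_i\ge0,\qquad \lambda_ip_i+\sum_{j\sim i}p_j\le\lambda_i\quad(i\in[k]). \tag{3}$$
Put $\Delta=d-2P$, and suppose for a contradiction that $\Delta\le1/3$. Then $2P-k\ge5/3$, so $H=\{i:p_i>1/2\}$ is nonempty. Let $a_i$ and $b_i$ be the total $p$-weights of $N(i)\cap H$ and $N(i)\setminus H$, and put $t_i=p_i+a_i+b_i$.

Choose $B$ by including each $j\notin H$ with probability $2p_j$. Independently, choose $J$ by the weighted Caro–Wei procedure: give each $i\in H$ an independent exponential clock of rate $p_i$, and include $i$ if its clock rings before those of its neighbours in $H$. Then $J$ is independent, and contains $i$ with probability $p_i/(p_i+a_i)$. Taking expectations in (2) and subtracting $2P$ gives
$$\Delta\ge\sum_{i\in H}\frac{p_i}{p_i+a_i}(m_i-2t_i). \tag{4}$$

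Suppose $i\in H$ is not full. Then $m_i=\lambda_i+1$, and (3) gives $t_i\le\lambda_i-(\lambda_i-1)p_i\le(\lambda_i+1)/2$. Its term in (4) is therefore at least
$$\frac{\lambda_i-1}{\lambda_i+1}(2p_i-1)\ge\frac{2p_i-1}{3}.$$

Let $F$ be the set of full indices in $H$. For $i\in F$ we have $t_i=P$, so its term is $\Delta p_i/\sum_{j\in H}p_j$. Also (3) gives $2p_i-1\le(\Delta+1)/(d-1)$. Put $\phi=\sum_Fp_i/\sum_Hp_i$. Since $\sum_H(2p_i-1)\ge2P-k\ge5/3$, inequality (4) yields
$$(1-\phi)\Delta\ge\frac13\sum_{i\in H\setminus F}(2p_i-1)\ge\frac19\Bigl(5-\frac{4|F|}{d-1}\Bigr)>0.$$
Thus $\Delta>0$, and $\phi\ge|F|/(2P)\ge|F|/d$. It follows that
$$3-\frac{3|F|}{d}\ge5-\frac{4|F|}{d-1},$$
that is, $|F|(d+3)\ge2d(d-1)$. This is impossible because $|F|\le d-2$. ∎

*Proof of Proposition 4.* We use induction on $k$, the case $k=1$ being trivial. For fixed $k$, we assume $P_i\subset\Sigma_i$ for spheres of dimensions $\lambda_i$, and use induction on $\sum\lambda_i$. Fix the simplex, the spheres and $s$, and let $f(n)$ be the maximum number of copies.

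If some $\lambda_i=0$, there are at most two choices for $x_i$, and induction on $k$ applies.

Suppose some $\lambda_i=1$. If another vertex of a copy is off the axis of the circle $\Sigma_i$, it determines $x_i$ up to two choices. Induction on $k$ handles these copies. In the remaining copies, $x_{-i}$ lies in the axis, a $(d-2)$-flat, at prescribed distances from the centre of $\Sigma_i$. There are $O(n^{\beta-1})$ possibilities for $x_{-i}$:

- For $d=4$, it consists of one point.
- For $d=5$, it consists of at most two points. If there are two, they subtend a prescribed angle at the centre, and we apply [CEGSW] after radial projection. (If one is the centre, or the angle is $0$, there are $O(n)$ possibilities.)
- For $d\ge6$, we use Theorem 1 in dimension $d-2$.

Since $|P_i|\le\min(n,s)$, there are $O(W(n))$ copies.

Now suppose all $\lambda_i\ge2$. By (G) and induction on $k$, only $O(W(n))$ copies have some $o_J$ in their affine span. If all copies are of this kind, we are done. Otherwise take $\tau_i$ from Lemma 5. They can be chosen to depend only on the graph and the $\lambda_i$, for which there are finitely many possibilities. Let $r$ be a large constant.

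We describe a step at index $i$. Apply Lemma 3 with $D=r^{\tau_i}$ to $P_i$ and the families $\{S(p,\rho_{ij}):p\in P_j\}$, $j\sim i$. There are $O(D^{\lambda_i})$ parts. Set aside two kinds of copies:

- those with $x_i$ in a part whose hull is a proper subsphere of $\Sigma_i$;
- those with $\Sigma_i\subset S(x_j,\rho_{ij})$ for some $j\sim i$.

In the second case $x_j$ lies in $\Sigma_j\cap\bigcap_{q\in\Sigma_i}S(q,\rho_{ij})$, which is a proper subsphere of $\Sigma_j$ because $j\sim i$. By induction on $\sum\lambda_i$, we have set aside $O_r(W(n))$ copies.

In every other copy, $S(x_j,\rho_{ij})$ splits the part containing $x_i$ for each $j\sim i$. Subdivide the parts into $O(D^{\lambda_i})$ pieces in total, each of size at most $\lceil|P_i|/D^{\lambda_i}\rceil$. Each piece gives a subproblem in which it replaces $P_i$, and each $P_j$ with $j\sim i$ is replaced by a subset of size $O(|P_j|/D)$.

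Perform this step for $i=1,\dots,k$ in turn, in all current subproblems. Put $\alpha'=\sum\lambda_i\tau_i<\alpha$. By (1), for $n\ge r$,
$$f(n)\le Cr^{\alpha'}f(Cn/r)+O_r(W(n)),$$
where $C\geq1$ does not depend on $r$. Choose $r\ge2C$ with $C^{1+\alpha}r^{\alpha'-\alpha}\le1/2$. Since $W(Cn/r)\le(C/r)^\alpha W(n)$, induction on $n$ gives $f(n)=O(W(n))$. ∎

## 4. An information inequality for two vertices

### 4.1. Normalized information

We use a self-contained version of Hrushovski's coarse dimension [H]. Fix $k\le d$. For $\nu=1,2,\dots$, let $\Omega_\nu$ be a nonempty set of copies of a $k$-vertex simplex in a set of $n=n_\nu$ points, where $n_\nu\to\infty$. The simplex may depend on $\nu$. Give each $\Omega_\nu$ the uniform probability measure.

The subsets of $\Omega=\bigsqcup_\nu\Omega_\nu$ whose probability in $\Omega_\nu$ tends to $1$ form a filter. Extend it to an ultrafilter $\mathcal U$, and call the members of $\mathcal U$ *large*.

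A *variable* is any function on $\Omega$, for example the vertex $x_i$. Juxtaposition denotes tuples of variables. We say that $A$ *determines* $x$ if $x$ is a function of $A$ on each $\Omega_\nu$. **Assertions about variables are understood to hold on a large set.** Because $\mathcal U$ is an ultrafilter, one of any finitely many exhaustive alternatives holds in this sense. In particular, a sphere-valued variable has a well-defined dimension.

At $\omega\in\Omega_\nu$, let $\pi(x|A)$ be the probability that $x=x(\omega)$ given $A=A(\omega)$. Define
$$\delta(x|A)=\lim_{\mathcal U}\bigl(-\log_n\pi(x|A)\bigr)\in[0,k].$$
We omit $A$ when it is constant. The chain rule $\delta(xy|A)=\delta(x|A)+\delta(y|xA)$ is immediate. We also have a counting characterization.

**(E)** $\delta(x|A)\le s$ if and only if, for every $\eta>0$, $x$ lies in a set of size $O(n^{s+\eta})$ determined by $A$.

For the forward direction, take the values of conditional probability at least $n^{-s-\eta}$. Conversely, the event that $x$ lies in such a set and $\pi(x|A)<n^{-s-2\eta}$ has probability $O(n^{-\eta})$, so it is not large.

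By (E), extra conditioning cannot increase $\delta$. Hence
$$I(x;y|A):=\delta(x|A)-\delta(x|yA)$$
is nonnegative. By the chain rule it is symmetric in $x$ and $y$.

For a vertex $y$, let $\Sigma(y|A)$ be the smallest sphere that is determined by $A$ and contains $y$. It exists because such spheres are closed under finite intersection and strict chains have bounded length.

### 4.2. Cutting and sampling

Fix distinct $i,j$, and write $x=x_i$, $y=x_j$ and $S(p)=S(p,\rho_{ij})$.

**Lemma 6.** *For every variable $A$ and every $t>0$, there is a variable $c$ determined by $yA$ such that:*

*(a) $\delta(c|xA)\le t\dim\Sigma(y|xA)$;*

*(b) either $I(x;y|Ac)\le I(x;y|A)-t$, or $\Sigma(y|Ac)\subset S(x)$.*

We call the variable constructed below a *cut of $y$ against $x$ over $A$, of depth $t$*.

*Proof.* On each fibre of $A$ in $\Omega_\nu$, apply Lemma 3 with $D=n^t$ to the set of values of $y$ and the multiset of hyperspheres $S(x(\omega))$. Let $c$ be the part containing $y$. Lemma 3(b) and (E) give (a).

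If $c\subset S(x)$, then $\Sigma(y|Ac)\subset\langle c\rangle\subset S(x)$. Otherwise $S(x)$ splits $c$. For given $A$ and $c$, the values of $x$ that split $c$ have total $\pi(\cdot|A)$-mass $O(n^{-t})$. So the event that $S(x)$ splits $c$ and $\pi(x|Ac)\le n^{t-\eta}\pi(x|A)$ has probability $O(n^{-\eta})$. Therefore $\delta(x|Ac)\le\delta(x|A)-t$. Since $\delta(x|yAc)=\delta(x|yA)$, this gives (b). ∎

Now fix $T\subset[k]\setminus\{i,j\}$, and suppose $A$ determines $x_T$. Put
$$\lambda=d-|T|,\qquad X=\bigcap_{l\in T}S(x_l,\rho_{il}),\qquad Y=\bigcap_{l\in T}S(x_l,\rho_{jl}).$$
By affine independence, the spheres $X\ni x$ and $Y\ni y$ have dimension $\lambda$, while $X\cap S(y)$ and $Y\cap S(x)$ have dimension $\lambda-1$. Define
$$\Phi(A)=\{p\in X:\Sigma(y|xA)\subset S(p)\}.$$
This is a sphere determined by $xA$, and $x\in\Phi(A)\subset X\cap S(y)$.

**Lemma 7.** *If $\Phi'$ is a sphere-valued variable with $\Phi(A)\subset\Phi'\subset X$, then*
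$$\delta(\Phi(A)\,|\,\Phi'A)\le\bigl(\dim\Phi'-\dim\Phi(A)\bigr)\,I(x;y|A).$$

*Proof.* We use Clarkson's sampling argument [C]. Put $I=I(x;y|A)$ and fix $\eta>0$. Let $Q$ be the set of $q\in\Sigma(y|xA)$ such that
$$\mathbb P(y=q\mid xA)\le n^{I+\eta}\,\mathbb P(y=q\mid A).$$
Then $Q$ is determined by $xA$ and contains $y$. For each value of $A$, take a sample $R$ of $M=\lceil n^{I+2\eta}\rceil$ independent points from the distribution of $y$ given $A$.

Fix $x$ and $A$, and draw one more sample point. Among the $M+1$ points, at most $d+2$ lie in $Q$ but outside the hull of the other sample points in $Q$. This is because any hull is generated by at most $d+2$ of its generating points. By symmetry, the expected mass of $Q\setminus\langle R\cap Q\rangle$ under $\mathbb P(\cdot|A)$ is $O(1/M)$. Its expected mass under $\mathbb P(\cdot|xA)$ is therefore $O(n^{-\eta})$.

Fix the samples so that $y\in Q\setminus\langle R\cap Q\rangle$ has probability $O(n^{-\eta})$. Then $y\in\langle R\cap Q\rangle$ on a large set, and minimality gives $\langle R\cap Q\rangle=\Sigma(y|xA)$. Hence
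$$\Phi(A)=X\cap\bigcap_{q\in R\cap Q}S(q).$$

Starting from $\Phi'$, intersect with these hyperspheres one at a time, lowering the dimension each time. After at most $e=\dim\Phi'-\dim\Phi(A)$ steps we reach $\Phi(A)$, or a two-point set containing it. Since $A$ determines $R$, there are $O(M^e)$ possibilities for $\Phi(A)$ given $\Phi'A$. Apply (E). ∎

### 4.3. The inequality

Call the pair $(x,y)$ *nondegenerate over $A$* if both of the following hold:

- no circle $C$ with $x\in C\subset X\cap S(y)$ is determined by $xA$;
- no circle $C$ with $y\in C\subset Y\cap S(x)$ is determined by $yA$.

The same is then true with any positive-dimensional sphere in place of a circle.

**Proposition 8.** *If $(x,y)$ is nondegenerate over $A$, then*
$$\delta(x|yA)+\delta(y|xA)\le(\lambda-1)\,I(x;y|A). \tag{5}$$
*Equivalently,*
$$\delta(y|xA)\le\frac{\lambda\,\delta(y|A)-\delta(x|A)}{\lambda+1}. \tag{6}$$

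*Proof.* Put $I=I(x;y|A)$ and fix $t>0$. Let $A_0=A$ and $A_{m+1}=A_mc_m$, where $c_m$ is a cut of $y$ against $x$ over $A_m$, of depth $t$. Every $A_m$ is determined by $yA$.

Since mutual information is nonnegative, there is a first index $M$ at which the first alternative of Lemma 6(b) fails. Thus
$$I(x;y|A_m)\le I-mt\qquad(0\le m\le M),$$
and $\Sigma(y|A_{M+1})\subset Y\cap S(x)$. By nondegeneracy this sphere has dimension $0$, so $\delta(y|A_{M+1})=0$. With $v_m=\dim\Sigma(y|xA_m)$, Lemma 6(a) and the chain rule give
$$\delta(y|xA)\le t\sum_{m=0}^Mv_m. \tag{7}$$

Put $\Phi_m=\Phi(A_m)$ for $m\le M$, and $\Phi_{M+1}=X\cap S(y)$. These spheres increase with $m$, and the last is determined by $yA$. Let $u_m=\dim\Phi_m$. Then $u_{M+1}=\lambda-1$, and $u_0=0$ by nondegeneracy. Hence $\delta(x|\Phi_0)=0$, and Lemma 7 gives
$$
\begin{aligned}
\delta(x|yA)&\le\sum_{m=0}^M\delta(\Phi_m|\Phi_{m+1}A_m)
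\le\sum_{m=0}^M(u_{m+1}-u_m)(I-mt)\\
&=(\lambda-1)(I-Mt)+t\sum_{m=0}^Mu_m.
\end{aligned}\tag{8}
$$

We claim that $u_m+v_m\le\lambda-1$ for $m\le M$. Each term is at most $\lambda-1$, so we may assume both are positive. All distances between $\Phi_m$ and $\Sigma(y|xA_m)$ are equal. Their direction spaces, of dimensions $u_m+1$ and $v_m+1$, are therefore orthogonal. Both lie in the normal space of $\operatorname{aff}(x_T)$, which has dimension $\lambda+1$, or in $\mathbb R^\lambda$ if $T=\varnothing$. This proves the claim.

Adding (7) and (8) bounds the left side of (5) by $(\lambda-1)(I+t)$. Let $t\to0$. ∎

## 5. A strict inequality on the 3-sphere

Call $(i,j)$ *oblique over $T$* if $T=\varnothing$, or if the components of $x_i$ and $x_j$ normal to $\operatorname{aff}(x_T)$ are not orthogonal. This is a property of the simplex. We keep the notation of Section 4.

**Proposition 9.** *Let $d\ge4$ and $|T|=d-3$, and let $(i,j)$ be oblique over $T$. If $g>0$ and $\delta(x|x_T),\delta(y|x_T)\le g$, then $\delta(xy|x_T)<3g/2$.*

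*Proof.* Translate the centres of the 3-spheres $X,Y$ to the origin of their common direction space $\mathbb R^4$. For $p\in X$ and $q\in Y$, the relation $q\in S(p)$ becomes $p\cdot q=\kappa$, where $\kappa\ne0$ by obliqueness. Three points of one sphere with a common neighbour are non-collinear and lie in a hyperplane missing the origin. They are thus linearly independent, and their common neighbours lie on a line. Hence:

**(K)** Three points of either sphere have at most two common neighbours on the other.

In this proof we take logarithms, and measure depths, to the base $N=n^{g/4}$. Thus $\delta(x|x_T),\delta(y|x_T)\le4$. Suppose that $\delta(xy|x_T)\ge6$.

*Step 1: the effect of a cut.* For $A$ determining $x_T$, define its *profile* to be
$$(a,b,I)=\bigl(\delta(x|yA),\ \delta(y|xA),\ I(x;y|A)\bigr).$$
If $a,b>0$, then (K) shows that the pair is nondegenerate over $A$, so $a+b\le2I$ by (5). For $A=x_T$ we have $a,b\ge2$ and $I\le2$. Its profile is therefore $(2,2,2)$.

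Suppose $a,b>0$ and $a+b=2I$, and cut $x$ against $y$ to depth $t<a/2$. By Lemma 6(a), the new profile has $a'\ge a-2t>0$ and $b'=b$. The second alternative of Lemma 6(b) would give $a'=0$ by nondegeneracy. So $I'\le I-t$. Now $a'+b'\le2I'$ forces
$$(a',b',I')=(a-2t,\ b,\ I-t).$$
The symmetric statement holds for cuts of $y$.

Obtain $B$ from $x_T$ by adjoining a cut of $x$ of depth $0.9$. Over $B$, take a cut $c$ of $x$ of depth $0.099$, and separately a cut $e$ of $y$ of depth $0.99$. The profiles are
$$B:(0.2,\,2,\,1.1),\qquad Bc:(0.002,\,2,\,1.001),\qquad Be:(0.2,\,0.02,\,0.11).$$
In particular, $\delta(xy|B)=3.3$. By (E), there is a large set $E$ on which, for each $\nu$ and each value of $B$:

- $x$ takes at most $N^{1.301}$ values, with at most $N^{1.004}$ in each $c$-part;
- $y$ takes at most $N^{3.101}$ values, with at most $N^{0.131}$ in each $e$-part.

For fixed $\nu$ and $B$, call the values of $(x,y)$ on $E$ *edges*. An edge $(p,q)$ is *paired* if there is another edge $(p',q)$ with $p'$ in the same $c$-part as $p$. On unpaired edges, $yBc$ determines $x$. Since $\delta(x|yBc)>0$, the edge $(x,y)$ is paired on a large set. To contradict $\delta(xy|B)=3.3$, it suffices to show that each value of $B$ has $O(N^{3.295})$ paired edges.

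*Step 2: counting paired edges.* There are at most $m=\lceil N^{2.305}\rceil$ ordered pairs $(p,p')$ of distinct values of $x$ in a common $c$-part. The 2-spheres $\sigma_p=Y\cap S(p)$ are distinct, so $\sigma_p\cap\sigma_{p'}$ is a circle or has at most one point. Pairs of the second kind account for at most $m$ edges. By (K), each circle comes from at most two ordered pairs. It remains to bound the incidences between these circles and the values of $y$.

Project $Y$ stereographically to $\mathbb R^3$ from a point on none of the $\sigma_p$. A surface of degree at most $D_0$ contains $O(1)$ of the $\sigma_p$, and $O(1)$ circles on each of the others. So it contains $O(N^{1.301})=o(m^{2/3})$ of our circles. After adding generic circles to bring their number to $m$, Zahl's theorem cuts them into $O(N^{3.1})$ arcs, with at most one arc through any two points.

By Lemma 3(b), a further $O(N^{0.99})$ cuts per circle ensure that each arc meets at most one $e$-part. There are now $O(N^{3.295})$ arcs and cutting points. An arc containing $h$ values of $y$ contains at least $h-1$ pairs from a common $e$-part, and no pair is counted twice. The number of incidences is therefore
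$$O(N^{3.295})+N^{3.101+0.131}=O(N^{3.295}).\qquad\blacksquare$$

## 6. Proof of Theorem 1

We use induction on $d$, and then on $k$. Proposition 4 with $s=n$ covers $k\le d-2$. The case $k=d+1$ follows from $k=d$, since a facet determines the last vertex up to two choices.

Suppose the theorem fails for some $k\in\{d-1,d\}$ but holds for $k-1$. Then there are sets of copies $\Omega_\nu$ as in Section 4 with $|\Omega_\nu|/n^\beta\to\infty$. In particular,
$$\delta(x_{[k]})\ge\beta,\qquad \delta(x_l)\le1\quad(l\in[k]). \tag{9}$$
The minimality of $k$ gives the following.

**(M)** No $x_l$ is determined by $x_{-l}$ up to two choices.

Otherwise some large set would have only $O(n^\beta)=o(|\Omega_\nu|)$ elements in $\Omega_\nu$, and its complement would also be large.

### 6.1. Minimality forces nondegeneracy

**Lemma 10.** *Let $i,j\notin T$ be distinct. If $k=d$, or if $k=d-1$ and $(i,j)$ is oblique over $T$, then $(x_i,x_j)$ is nondegenerate over $x_T$.*

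*Proof.* Suppose not. By symmetry, we may assume that $A=x_Tx_j$ determines a circle $C$ through $x_j$ whose axis contains $x_i$ and $x_T$. Put $\Pi=L(C)$ and $F=\operatorname{aff}(x_T,x_j)$. The axis does not contain $x_j$, so it meets $F$ exactly in $\operatorname{aff}(x_T)$.

*The case $k=d$.* Either $F$ is a point, or $\Pi$ is orthogonal to its hyperplane $\operatorname{aff}(x_T)$. Hence $C\not\subset F$, and we can choose $o\in C\setminus F$ determined by $A$.

If $o\in\operatorname{aff}(x_{[k]})$, then $o$ has a nonzero barycentric coordinate at some $l\notin T\cup\{j\}$, and (G) contradicts (M). Otherwise $x_i$ has prescribed distances to the $d$ affinely independent points $o,x_{-i}$. This again contradicts (M).

*The case $k=d-1$.* Let $K=[k]\setminus(T\cup\{j\})$, and let $V$ be the normal space of $F$. Then $\dim V=|K|+2$. For $l\in K$, write $x_l=z_l+v_l$ with $z_l\in F$ and $v_l\in V$. The points $z_l$ are determined by $A$. The vectors $v_l$ are linearly independent, with prescribed inner products. For $Z\subset K$, let $V_Z=\operatorname{span}(v_l:l\in Z)$. Let $\Pi'$ be the orthogonal projection of $\Pi$ to $V$.

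Obliqueness says that $z_i\notin\operatorname{aff}(x_T)$. So $z_i$ is off the axis of $C$, while $x_i$ is on it. Therefore
$$v_i\not\perp\Pi'. \tag{10}$$
Moreover, $\dim\Pi'=2$. Indeed, a nonzero vector of $\Pi$ parallel to $F$ would be a normal to the hyperplane $\operatorname{aff}(x_T)$ of $F$. It would be orthogonal to $v_i$ and to $x_i-x_l$ for $l\in T$, which forces $z_i\in\operatorname{aff}(x_T)$.

Since $x_i$ lies on the axis of $C$, the projection of $v_i$ to $\Pi'$ is determined by $A$. If $\Pi'\cap V_{K\setminus\{i\}}=0$, then $x_{-i}$ determines the projection of $v_i$ to a hyperplane of $V$. As $|v_i|$ is prescribed, this contradicts (M).

So there is a minimal set $Z\subset K\setminus\{i\}$ with $\Pi'\cap V_Z\ne0$. It is nonempty, and we may assume it is constant. Put $U=\Pi'+V_Z$. Then $\dim U\le|Z|+1$, so minimality gives
$$U=\Pi'\oplus V_{Z\setminus\{l\}}\qquad(l\in Z).$$

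Fix $l\in Z$. The plane $U_l=U\cap V_{Z\setminus\{l\}}^\perp$ is determined by $x_{-l}$. Given $x_{-l}$, the vector $v_l\in U$ has a known component in $V_{Z\setminus\{l\}}$ and a known length. It therefore lies on a known circle parallel to $U_l$. If $v_i\not\perp U_l$, the prescribed value of $v_i\cdot v_l$ leaves at most two choices for $v_l$, contradicting (M).

Hence the projection of $v_i$ to $U$ lies in $V_{Z\setminus\{l\}}$ for every $l\in Z$. These spaces have intersection $0$. So $v_i\perp U\supset\Pi'$, contradicting (10). ∎

### 6.2. The case $k=d$

For $0\le s\le d-1$, let $h_s$ be the average of $\delta(x_j|x_T)$ over $|T|=s$ and $j\notin T$. By Lemma 10, we may average (6) to obtain
$$h_{s+1}\le\frac{d-s-1}{d-s+1}\,h_s,\qquad\text{and hence}\qquad h_s\le\frac{(d-s)(d-s+1)}{d(d+1)}.$$
Averaging the chain rule over all orders of the vertices gives
$$\delta(x_{[d]})=\sum_{s=0}^{d-1}h_s\le\frac{d+2}{3}.$$
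For $d\ge6$ this is less than $\beta$, contradicting (9).

For $d\in\{4,5\}$ it equals $\beta$. Then (9) forces $\delta(x_j)=1$ for all $j$, and equality in every instance of (6) that we averaged. By induction on $|T|$, we have $\delta(x_j|x_T)=h_{|T|}>0$ for all $j\notin T$. In particular, whenever $|T|=d-3$ and $i,j\notin T$ are distinct,
$$\delta(x_i|x_T)=\delta(x_j|x_T)=h_{d-3},\qquad\delta(x_ix_j|x_T)=\tfrac32h_{d-3}.$$

The face $x_1,\dots,x_{d-1}$ has $d-1$ facet normals in a space of dimension $d-2$. They cannot be pairwise orthogonal, so one of its dihedral angles is not right. Thus some pair $(i,j)$ is oblique over $T=[d-1]\setminus\{i,j\}$. This contradicts Proposition 9.

### 6.3. The case $k=d-1$

Label each simplex so that $x_1x_2$ is a longest edge, and put $G_{ij}=(x_i-x_1)\cdot(x_j-x_1)$. Then $G_{2j}>0$, so $(2,j)$ is oblique over $\{1\}$ for all $j\ge3$.

When $d=5$, we can also arrange that $(3,4)$ is oblique over $\{1,2\}$. If it is not, then $G_{34}=G_{23}G_{24}/G_{22}\ne0$, and
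$$G_{33}G_{24}-G_{23}G_{34}=G_{24}\bigl(G_{33}-G_{23}^2/G_{22}\bigr)\ne0.$$
Exchanging the labels $2$ and $3$ then gives all the required obliqueness relations.

Put
$$h=\delta(x_1),\quad g=\frac{d-h}{d+1},\quad h'=\delta(x_2|x_1),\quad g'=\frac{(d-1)g-h'}{d}.$$
Apply Lemma 10 and (6), first with $T=\varnothing$ and then with $T=\{1\}$. This gives
$$\delta(x_j|x_1)\le g\quad(j\ge2),\qquad\delta(x_j|x_1x_2)\le g'\quad(j\ge3).$$
In particular, $h'\le g$ and $g'>0$.

In each dimension we will prove a bound $\delta(x_3\cdots x_k|x_1x_2)\le\gamma g'+\theta$ with $0\le\gamma\le d$. It implies $\delta(x_{[k]})\le h+h'+\gamma g'+\theta$. This expression is nondecreasing in $h'$. After substituting $h'=g$, it is nondecreasing in $h\le1$. Hence
$$\delta(x_{[k]})\le\frac{2d}{d+1}+\frac{(d-1)(d-2)}{d(d+1)}\,\gamma+\theta. \tag{11}$$
It remains to make the right side smaller than $\beta$.

**Dimension 4.** Only $x_3$ remains, so take $\gamma=1$ and $\theta=0$. The bound is $19/10<2$.

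**Dimension 5.** Proposition 9 allows $\gamma=3/2$ and $\theta=0$. The bound is $34/15<7/3$.

**Dimension 6, and dimensions at least 8.** Fix $\eta>0$. By (E), each $x_j$ with $j\ge3$ lies in a set
$$P_j\subset S(x_1,\rho_{1j})\cap S(x_2,\rho_{2j})$$
of size $O(n^{g'+\eta})$ determined by $x_1x_2$. Project orthogonally along $x_2-x_1$. On each $P_j$ this projection is a translation. It sends $(x_3,\dots,x_k)$ to a copy of a fixed simplex with $(d-1)-2$ vertices in $\mathbb R^{d-1}$.

Proposition 4 in dimension $d-1$ therefore allows $\gamma=(d-1)/2$ and $\theta=0$. The bound (11) becomes
$$\frac{d-1}{2}+\frac{3d-1}{d(d+1)}.$$
The last fraction is less than $1/2$ for $d=6$, and less than $1/3$ for $d\ge8$. So the bound is less than $\beta$.

**Dimension 7.** We use the same projection, but first arrange that each $P_j$ has $O(n^{1/3+\eta})$ points on any circle. We have
$$I(x_1;x_j)+I(x_2;x_j|x_1)+\delta(x_j|x_1x_2)=\delta(x_j)\le1.$$
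If the last term on the left is at most $1/3$, we can take $|P_j|=O(n^{1/3+\eta})$.

Otherwise one of the first two terms is at most $1/3$. Accordingly, cut $x_j$ to depth $1/3+\eta$, either against $x_1$ over a constant $A$, or against $x_2$ over $A=x_1$. The first alternative of Lemma 6(b) is impossible. By nondegeneracy, $\Sigma(x_j|Ac)$ has at most two points. So we may restrict $P_j$ to at most two points in each part of the cut. Lemma 3(b) then gives the required bound on circles.

Proposition 4 in dimension $6$, with $s=O(n^{1/3+\eta})$, now allows $\gamma=17/6$ and $\theta=1/18$. The bound (11) is
$$\frac74+\frac{15}{28}\cdot\frac{17}{6}+\frac1{18}=\frac{1675}{504}<\frac{10}{3}.$$

Every case contradicts (9). This completes the proof of Theorem 1. ∎
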